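\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\res}{\llcorner}
\newcommand{\ld}{[\![}
\newcommand{\rd}{]\!]}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Markov decomposition of acyclic currents]{Markov decomposition of acyclic normal currents in a metric space}
\author{Claude}
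\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an acyclic normal one-dimensional current in a Polish space has a decomposition in arcs which is a time-homogeneous Markov process. This strengthens the theorems of Smirnov and of Paolini and Stepanov under the same hypotheses, and holds also for locally normal currents. In nonseparable spaces the customary set-theoretic assumption is shown to be necessary. The method also gives a Markov representation of absolutely continuous curves in Wasserstein spaces, answering a question of Boubel and Juillet.
\end{abstract}

\maketitle

\section{Introduction}

This paper is devoted to Theorem~\ref{th_main}, according to which an acyclic normal one-dimensional current in a complete metric space can be decomposed in arcs that have no memory. That is, given the point where an arc currently is, its earlier and its later course are independent. Currents are understood in the sense of Ambrosio and Kirchheim~\cite{AK}.

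Without the Markov property this is due to Smirnov in Euclidean space (theorem~C from~\cite{Smi}) and to Paolini and Stepanov in metric spaces (theorem~5.1 from~\cite{PS1}). Later work enlarged the class of currents that can be decomposed to cycles~\cite{PS2}, to locally normal currents~\cite{ARV} and, with fragments in place of curves, to all currents of finite mass~\cite{AB,BCTVW}. These results do not say how the curves are continued where they overlap. For a flow on a finite acyclic graph there is a natural rule: leave each vertex along an edge chosen with probability proportional to its flux. Theorem~\ref{th_main} provides a rule depending only on the position for every acyclic normal current. As far as we know it is new already in $\R^n$. Theorem~\ref{th_local} extends it to the acyclic currents of~\cite{ARV}.

The closest earlier results concern curves of measures. Boubel and Juillet~\cite{BJ1,BJ2} proved that a curve of finite energy in the Wasserstein space over $\R$ is represented by a Markov process of least action. Their proof uses the order of the line, and they asked what happens in higher dimension. Pitcho obtained Markov representations under a regularity hypothesis on a given measure on paths~\cite{Pit1}, and for vector fields singular on a countable set of times~\cite{Pit2}. The difficulty is that the Markov property survives neither weak limits nor convex combinations. Krylov's selection method~\cite{Kry} does not apply, since it does not keep the marginals. In Appendix~\ref{sec_app} we settle the existence question in every Polish space. That appendix is independent of the rest and shows the method in its simplest form.

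We use the operation of making a measure Markov at finitely many places, as in~\cite{BJ1,Pit1}, but we do not pass to a limit in it. Instead we take a minimal closed set of decompositions stable under splicing along level sets, and show that its generic element is Markov. The combination of a minimal invariant set with Baire's theorem is borrowed from the proof of the Ryll-Nardzewski theorem in~\cite{NA}.

As in~\cite{PS1,ARV}, mass measures are required to be tight. This is automatic when the density character of the space is an Ulam number. Theorem~\ref{th_ulam} shows that this assumption cannot be removed, even from the original theorem of Paolini and Stepanov. Two stronger statements that we do not prove are recorded in Remark~\ref{rem_open}.

\section{Notation and preliminaries}

Unless otherwise stated, $(E,d)$ is a complete separable metric space. We write $\Lip(E)$ and $\Lip_b(E)$ for the Lipschitz and the bounded Lipschitz functions. For a signed Borel measure $\sigma$ we denote by $\sigma^\pm$ its positive and negative parts and by $\|\sigma\|$ its total variation. Narrow convergence is convergence against bounded continuous functions. On a Polish space there is a countable family of bounded Lipschitz functions that is dense in $L^2$ of every finite Borel measure; we call such a family \emph{universal}.

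\subsection{Currents}
All currents are real and one-dimensional. The mass measure of $T$ is $\mu_T$, its mass is $\MM(T)$, and $T$ is normal if $\partial T$ is a finite measure. A \emph{cycle} of $T$ is a current $C$ with $\partial C=0$ and $\mu_C+\mu_{T-C}=\mu_T$, and $T$ is \emph{acyclic} if it has no nonzero cycle. A Lipschitz curve $\theta$ has length $\ell(\theta)$ and defines the current $\ld\theta\rd(f\,d\pi):=\int (f\circ\theta)(\pi\circ\theta)'\,dt$. We will use proposition~3.8 and theorem~5.1 from~\cite{PS1} in the following form.

\begin{theorem}[Paolini--Stepanov]\label{th_PS}
Every normal current $S$ in $E$ can be written as $S=A+C$, where $C$ is a cycle of $S$ and $A=\int\ld\theta\rd\,d\eta(\theta)$ for a finite measure $\eta$ on injective Lipschitz curves. Moreover $\MM(A)=\int\ell\,d\eta$, and the initial and the terminal points are distributed according to $(\partial S)^-$ and $(\partial S)^+$.
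\end{theorem}

Given $T$ and $\pi\in\Lip(E)$, let $D\pi$ be a Borel function with $|D\pi|\le\Lip(\pi)$ and
\[
T(f\,d\pi)=\int f\,D\pi\,d\mu_T\qquad\text{for all bounded Borel } f.
\]
The map $D$ is linear, and $D\pi_n\to D\pi$ weakly in $L^2(\mu_T)$ if $\pi_n\to\pi$ pointwise with bounded Lipschitz constants. For $\pi_i\in\Lip_b(E)$ and $\psi\in C^1(\R^n)$ one has
\[
D\psi(\pi_1,\dots,\pi_n)=\sum_i\partial_i\psi(\pi_1,\dots,\pi_n)\,D\pi_i .
\]
This follows from theorem~3.5 from~\cite{AK} by polarization and polynomial approximation.

\subsection{Paths}
A \emph{path} is a $1$-Lipschitz map $\gamma\colon[0,\zeta]\to E$, where $0\le\zeta=\zeta(\gamma)<\infty$. It is \emph{trivial} if $\zeta=0$, and an \emph{arc} if it is injective. Paths form a Polish space $\Omega$ with the distance
\[
|\zeta_1-\zeta_2|+\sup_{t\ge0}d\big(\gamma_1(t\wedge\zeta_1),\gamma_2(t\wedge\zeta_2)\big).
\]
Following~\cite{PS1}, we call a finite positive Borel measure $\eta$ on $\Omega$ a \emph{transport}, and denote by $\eta(0)$ and $\eta(1)$ the distributions of the initial and of the terminal point.

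Let $\hat\eta:=1_{\{0<t<\zeta(\gamma)\}}\,dt\,d\eta(\gamma)$, a measure on pairs $(\gamma,t)$. The \emph{position}, the \emph{past} and the \emph{future} of such a pair are
\[
X:=\gamma(t)\in E,\qquad X^-:=\gamma|_{[0,t]}\in\Omega,\qquad X^+:=\gamma(t+\cdot)|_{[0,\zeta-t]}\in\Omega .
\]
We call $X_\#\hat\eta$ the \emph{occupation measure} of $\eta$. The next lemma is a variant of the compactness argument in~\cite{PS1}.

\begin{lemma}\label{lm_tight}
If the occupation measures of $\eta_n$ are bounded above by one finite measure $\mu$, and $\eta_n(0)$ converge in total variation, then $\{\eta_n\}$ is narrowly relatively compact.
\end{lemma}

\begin{proof}
Given $\eps>0$, choose compact sets $C_k$ with $\eta_n(0)(E\setminus C_0)\le\eps$ for all $n$ and $\mu(E\setminus C_k)\le\eps4^{-k}$ for $k\geq1$. Outside a set of $\eta_n$-measure at most $3\eps$, a path starts in $C_0$, has $\zeta\le\mu(E)/\eps$, and spends time at most $2^{-k}$ outside $C_k$ for each $k\ge1$. It then stays in the compact set $\bigcap_k\{d(\cdot,C_0\cup C_k)\le2^{-k}\}$. The theorems of Ascoli--Arzel\`a and Prokhorov give the claim.
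\end{proof}

\subsection{Markov transports}
Conditional expectations are taken with respect to $\hat\eta$ unless another measure is indicated.

\begin{definition}\label{def_markov}
A transport $\eta$ with finite occupation measure is \emph{Markov} if $X^-$ and $X^+$ are conditionally independent given $X$. Equivalently, there is a Borel family $\{P_x\}_{x\in E}$ of probability measures on $\Omega$ such that
\[
\EE[G(X^+)\mid X^-]=\int G\,dP_X\qquad\text{for all bounded Borel } G.
\]
\end{definition}

\begin{remark}
The past includes the elapsed time, so this is a time-homogeneous property. Indeed, let $\mu$ be the occupation measure and fix any $s\ge0$. The shift $(\gamma,t)\mapsto(\gamma,t+s)$ maps $\hat\eta\res\{t+s<\zeta\}$ to $\hat\eta\res\{t>s\}$. Hence under $\int P_x\,d\mu(x)$, given $\gamma|_{[0,s]}$ and $s<\zeta$, the rest of the path has law $P_{\gamma(s)}$. It follows that the operators $f\mapsto\int_{\{s<\zeta\}}f(\gamma(s))\,dP_x$ form a semigroup of positive contractions in every $L^p(\mu)$.
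\end{remark}

\begin{example}
Let two arcs have different initial and different terminal points, and let their intersection be a middle segment run in the same direction. The sum of the two Dirac masses is a decomposition as in Theorem~\ref{th_PS}, but it is not Markov. The Markov decomposition gives weight $1/2$ to each of the four routes. If the two arcs are moved slightly apart, the sum of the Dirac masses is Markov. So the property is lost in the limit, and polyhedral approximation alone cannot give it.
\end{example}

For a bounded Borel $f\colon E\to\R$ put $Z_f(\gamma):=\int_0^\zeta e^{-r}f(\gamma(r))\,dr$.

\begin{lemma}\label{lm_crit}
If $\EE[Z_f(X^+)\mid X^-]$ is a function of $X$ for every bounded Borel $f$, then $\eta$ is Markov.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the space of bounded Borel $G$ on $\Omega$ for which $\EE[G(X^+)\mid X^-]=g(X)$ for some $g$. It contains the constants and is closed under bounded pointwise limits. For $h\in L^1(0,\infty)$ put
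\[
J_{h,f}G(\gamma):=\int_0^\zeta h(r)f(\gamma(r))\,G(\gamma(r+\cdot))\,dr .
\]
Let first $h(r)=e^{-r}$ and $G\in\mathcal H$. For a bounded Borel $F$ on $\Omega$ let $\tilde F(\gamma):=\int_0^\zeta e^{t-\zeta}F(\gamma|_{[0,t]})\,dt$. By Fubini's theorem,
\begin{align*}
\int F(X^-)\,J_{h,f}G(X^+)\,d\hat\eta&=\int\tilde F(X^-)f(X)G(X^+)\,d\hat\eta\\
&=\int\tilde F(X^-)f(X)g(X)\,d\hat\eta=\int F(X^-)Z_{fg}(X^+)\,d\hat\eta .
\end{align*}
Hence $J_{h,f}G\in\mathcal H$. Applying $J_{h,1}$ repeatedly we get the same for the weights $r^ke^{-r}$, and then by density for all $h\in L^1$.

Now take $h=n1_{[r,r+1/n]}$, $f$ continuous, and let $n\to\infty$. By induction on $k$, the space $\mathcal H$ contains all functions $\prod_{i=1}^k1_{\{t_i<\zeta\}}f_i(\gamma(t_i))$ with $f_i\in C_b(E)$; here we use that they are right continuous along shifts. These functions form a multiplicative class generating the Borel sets of $\{\zeta>0\}$. The monotone class theorem concludes the proof.
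\end{proof}

\section{Transports tangent to a current}

In this and the next two sections $T$ is a fixed acyclic normal current, $\mu:=\mu_T$ and $\nu^\pm:=(\partial T)^\pm$. For Borel $0\le g\le1$ the current $T\res g$ has mass measure $g\mu$. Therefore
\begin{equation}\label{eq_acyc}
\partial(T\res g)=0\quad\text{implies}\quad g=0\quad\mu\text{-a.e.}
\end{equation}
By duality this yields functions which increase along most of $T$.

\begin{lemma}\label{lm_time}
For every $\eps>0$ there is a $\pi\in\Lip_b(E)$ with $\int(1-D\pi)^+\,d\mu<\eps$.
\end{lemma}

\begin{proof}
Otherwise the constant $1$ is not in the $L^1(\mu)$-closure of the convex cone $\{D\pi-u:\pi\in\Lip_b(E),\ u\ge0\}$. By the Hahn--Banach theorem there is a $g$ with $|g|\le1$, $\int g\,d\mu>0$ and $\int g(D\pi-u)\,d\mu\le0$ on this cone. Then $g\ge0$ and $\int gD\pi\,d\mu=0$ for all $\pi$, contrary to~\eqref{eq_acyc}.
\end{proof}

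\begin{definition}
We denote by $\K$ the set of transports $\eta$ with occupation measure $\mu$ such that for every $\pi\in\Lip(E)$
\begin{equation}\label{eq_tangent}
(\pi\circ\gamma)'(t)=D\pi(\gamma(t))\qquad\text{for $\hat\eta$-a.e.\ }(\gamma,t).
\end{equation}
\end{definition}

If $\eta\in\K$, then $T=\int\ld\gamma\rd\,d\eta$. The chain
\[
\MM(T)\le\int\MM(\ld\gamma\rd)\,d\eta\le\int\ell\,d\eta\le\int\zeta\,d\eta=\MM(T)
\]
consists of equalities, so a.e.\ path has unit speed. Since $\eta(1)-\eta(0)=\partial T$, there is a measure $\kappa_\eta\ge0$ with
\[
\eta(0)=\nu^-+\kappa_\eta,\qquad\eta(1)=\nu^++\kappa_\eta .
\]
It records superfluous cuts of the paths. We allow such cuts during the construction and remove them at the end. Put $\K_0:=\{\eta\in\K:\kappa_\eta=0\}$. We equip $\K$ with the sum of a distance inducing narrow convergence and of $\|\kappa_\eta-\kappa_{\eta'}\|$.

\begin{lemma}\label{lm_comp}
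If $\eta_n\in\K$ and $\kappa_{\eta_n}$ converge in total variation, then a subsequence of $\eta_n$ converges in $\K$. In particular $\K$ is complete and $\K_0$ is compact. The map $\eta\mapsto\hat\eta$ is narrowly continuous on $\K$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lm_tight} we may assume $\eta_n\to\eta$ narrowly. With $\pi$ as in Lemma~\ref{lm_time}, \eqref{eq_tangent} gives $\zeta\le2\|\pi\|_\infty+\int_0^\zeta(1-D\pi)^+(\gamma)\,dt$ for $\eta_n$-a.e.\ $\gamma$. Therefore
\[
\int_{\{\zeta>L\}}\zeta\,d\eta_n\le2\|\pi\|_\infty\,\mu(E)/L+\eps .
\]
Thus $\zeta$ is uniformly integrable, $\hat\eta_n\to\hat\eta$ narrowly, and $\eta$ has occupation measure $\mu$.

For $\pi\in\Lip(E)$ let
\[
\Psi_g(\gamma):=\sup_{t\le\zeta}\Big|\pi(\gamma(t))-\pi(\gamma(0))-\int_0^tg(\gamma(r))\,dr\Big|.
\]
If $g\in C_b(E)$, then $\Psi_g$ is continuous, so that $\int\Psi_g\,d\eta\le\liminf_n\int\Psi_g\,d\eta_n\le\|g-D\pi\|_{L^1(\mu)}$. Hence $\int\Psi_{D\pi}\,d\eta\le2\|g-D\pi\|_{L^1(\mu)}$ for all such $g$, which proves~\eqref{eq_tangent}.
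\end{proof}

The following refinement of Theorem~\ref{th_PS} is of a known kind. The device of embedding by countably many Lipschitz functions comes from~\cite{AT,ST}.

\begin{lemma}\label{lm_nonempty}
The set $\K_0$ is nonempty.
\end{lemma}

\begin{proof}
Choose bounded $1$-Lipschitz functions $\pi_k$ such that every $1$-Lipschitz function is a pointwise limit of a subsequence. In particular $d(x,y)=\sup_k|\pi_k(x)-\pi_k(y)|$. With $a_k:=2^{-k}/(1+\|\pi_k\|_\infty)$, define maps from $E$ to the Hilbert space $\ell^2$ by $\Phi:=(a_k\pi_k)_k$ and $v:=(a_kD\pi_k)_k$. The map $\Phi$ is Lipschitz and injective, so it has Borel image and Borel inverse.

Let $S:=\Phi_\#T$. A $1$-Lipschitz function on $\ell^2$ is a pointwise limit of smooth $1$-Lipschitz functions of finitely many coordinates. So the chain rule gives $\mu_S\le m:=\Phi_\#(|v|\mu)$. Write $S=A+C$ and $A=\int\ld\theta\rd\,d\eta'$ as in Theorem~\ref{th_PS}, with the curves parameterized by arclength.

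For a current $R$ in $\ell^2$ the vector measure $\vec R:=(R\res dy_k)_k$ has variation at most $\mu_R$. Let $e:=(v/|v|)\circ\Phi^{-1}$ on $\Phi(\{v\ne0\})$, and $e:=0$ elsewhere. Then $\vec S=em$ and
\[
\|m\|=\iint e(\theta)\cdot\theta'\,dt\,d\eta'+\int e\cdot d\vec C\le\int\ell\,d\eta'+\MM(C)=\MM(S)\le\|m\|.
\]
So $\theta'=e(\theta)$ a.e., and in particular $\theta(t)\in\Phi(\{v\neq0\})$ a.e. The occupation measure of $\eta'$ is therefore $|\vec A|\le m$. Write it as $\Phi_\#(g|v|\mu)$, where $0\le g\le1$ and $g=0$ on $\{v=0\}$.

Change the parameter by $ds=dt/|v(\Phi^{-1}(\theta(t)))|$. The new duration has integral $\int g\,d\mu<\infty$, and the new curve solves $\tilde\theta'=v(\Phi^{-1}(\tilde\theta))$ a.e. Its $k$-th coordinate is $a_k$-Lipschitz. Hence $\Phi^{-1}\circ\tilde\theta$, which is defined a.e., extends to a path $\gamma$ with $\Phi\circ\gamma=\tilde\theta$.

The resulting transport $\eta$ has $\eta(0)=\nu^-$, $\eta(1)=\nu^+$ and occupation measure $g\mu$. It satisfies~\eqref{eq_tangent} for all $\pi_k$, and hence for all $\pi$, by weak convergence of both sides in $L^2(\hat\eta)$. Thus $\int\ld\gamma\rd\,d\eta=T\res g$ has the same boundary as $T$. By~\eqref{eq_acyc} applied to $1-g$ we get $g=1$.
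\end{proof}

\section{Splicing of transports}

For $\pi\in\Lip_b(E)$ let
\[
\sigma_c:=\partial(T\res\{\pi<c\})-(\partial T)\res\{\pi<c\}.
\]
By the slicing theorem (theorem~5.6 from~\cite{AK}), for a.e.\ $c$ this is a finite measure concentrated on $\{\pi=c\}$, and
\begin{equation}\label{eq_slice}
\int_\R\sigma_c^\pm\,dc=(D\pi)^\pm\mu .
\end{equation}
Such a level $c$ is called \emph{regular} if, in addition, $\mu$ and $\nu^\pm$ do not charge $\{\pi=c\}$ and
\begin{equation}\label{eq_reg}
\lim_{r\downarrow0}\frac1r\int_{\{c-r<\pi<c\}}|D\pi|\,d\mu=\lim_{r\downarrow0}\frac1r\int_{\{c<\pi<c+r\}}|D\pi|\,d\mu=\|\sigma_c\| .
\end{equation}
By~\eqref{eq_slice} and Lebesgue's differentiation theorem a.e.\ level is regular. For a regular $c$ we call $U:=\{\pi<c\}$ a \emph{half-space}, $\{\pi=c\}$ its \emph{wall} and $\sigma:=\sigma_c$ its \emph{flux}. Then $U':=\{\pi>c\}$ is a half-space with flux $-\sigma$.

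The \emph{pieces} of a path $\gamma$ in an open set $V$ are its restrictions to the closures of the connected components of $\gamma^{-1}(V)$, shifted to start at time zero. We put
\[
\eta|V:=\int\sum_{\theta\text{ piece of $\gamma$ in $V$}}\delta_\theta\,d\eta(\gamma).
\]
The next lemma says that all elements of $\K$ cross a wall at the same places.

\begin{lemma}\label{lm_wall}
Let $U$ be a half-space with flux $\sigma$, and let $\eta\in\K$.
\begin{itemize}
\item[(i)] One has $(\eta|U)(0)=\eta(0)\res U+\sigma^-$ and $(\eta|U)(1)=\eta(1)\res U+\sigma^+$.
\item[(ii)] Almost every path meets the wall finitely many times, and changes side at each such time in $(0,\zeta)$.
\item[(iii)] The map $\eta\mapsto\eta|U$ is narrowly continuous on $\K$.
\end{itemize}
\end{lemma}

\begin{proof}
An endpoint of a piece is either on the wall or an endpoint of the path. Let $a_0$ and $a_1$ be the parts of $(\eta|U)(0)$ and $(\eta|U)(1)$ on the wall. On a piece with $k$ endpoints on the wall, the integral of $|(\pi\circ\gamma)'|$ over $\{c-r<\pi\circ\gamma<c\}$ is at least $kr$ for small $r$. By Fatou's lemma, \eqref{eq_tangent} and~\eqref{eq_reg}, we get $\|a_0\|+\|a_1\|\le\|\sigma\|$. On the other hand $\eta|U$ represents $T\res U$, so $a_1-a_0=\sigma$. This forces $a_1=\sigma^+$ and $a_0=\sigma^-$, which is~(i).

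By~(i) for $U$ and $U'$, a.e.\ path has finitely many pieces on either side. It spends no time on the wall, so it meets the wall finitely often. If it does not change side at an interior time, the point of contact ends one piece and starts another on the same side. This is excluded for a.e.\ path because $\sigma^+\perp\sigma^-$. Thus~(ii) holds.

Let $\eta_n\to\eta$ in $\K$. By~(i) the initial measures of $\eta_n|U$ converge in total variation. By Lemma~\ref{lm_tight} it suffices to identify a narrow limit point $\rho$ of $\eta_n|U$. Let $p(\gamma,t)$ be the piece of $\gamma$ in $U$ containing the time $t$. For $G\in C_b(\Omega)$ the function $1_U(X)G(p)$ is continuous at $\hat\eta$-a.e.\ point, by~(ii). Since $\hat\eta_n\to\hat\eta$,
\[
\int\zeta G\,d(\eta_n|U)=\int1_U(X)G(p)\,d\hat\eta_n\longrightarrow\int\zeta G\,d(\eta|U).
\]
So $\rho=\eta|U$ on $\{\zeta>0\}$. The two measures have the same initial measure, hence they agree on trivial paths too.
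\end{proof}

Let $\alpha,\beta\in\K$. The pieces of $\alpha|U$ that end on the wall end there with distribution $\sigma^+$. The pieces of $\beta|U'$ that start on the wall start with the same distribution. For $x$ on the wall let $B_x$ be the conditional law of the latter pieces given the initial point $x$. For $x$ off the wall let $B_x$ be the Dirac mass at the trivial path at $x$.

\begin{definition}
The \emph{splice} $\alpha*_U\beta$ is the sum of two transports. The first is obtained from $\alpha|U$ by prolonging each path, ending at $x$ say, by an independent path with law $B_x$. The second is the part of $\beta|U'$ that does not start on the wall. A set $\cS\subset\K$ is \emph{stable} if $\alpha*_U\beta\in\cS$ for all $\alpha,\beta\in\cS$ and all half-spaces $U$.
\end{definition}

Thus paths are joined where they pass from $U$ to $U'$, and left cut where they pass back. The splice has the pieces of $\alpha$ in $U$ and those of $\beta$ in $U'$. So it belongs to $\K$, and by Lemma~\ref{lm_wall}(i)
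\begin{equation}\label{eq_cost}
\kappa_{\alpha*_U\beta}=\kappa_\alpha\res U+\kappa_\beta\res U'+\sigma^- .
\end{equation}
Because of these cuts no path uses $\alpha$ or $\beta$ twice, which gives the following continuity.

\begin{lemma}\label{lm_sep}
The map $*_U\colon\K\times\K\to\K$ is continuous in each variable separately.
\end{lemma}

\begin{proof}
By~\eqref{eq_cost} only narrow convergence has to be checked. Let $\alpha_n\to\alpha$. For $G_1,G_2\in C_b(\Omega)$ the function $u(x):=\int G_2\,dB_x$ is bounded and Borel. We have $\alpha_n|U\to\alpha|U$ narrowly, and the terminal measures converge in total variation. Approximating $u$ in $L^1((\alpha|U)(1))$ by continuous functions with the same bound, we get
\[
\int G_1(\gamma)u(\gamma(\zeta))\,d(\alpha_n|U)\to\int G_1(\gamma)u(\gamma(\zeta))\,d(\alpha|U).
\]
So the joint laws of a piece and its prolongation converge narrowly. Concatenation is continuous on the closed set of pairs of paths with matching endpoints, hence $\alpha_n*_U\beta\to\alpha*_U\beta$. For the second variable one argues in the same way, prolonging the paths of $\beta|U'$ backwards.
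\end{proof}

\section{Transports without memory}

We measure the failure of the Markov property with a class of functionals adapted to splicing.

\begin{definition}
A \emph{test} is a triple $\tau=(V,f,\varphi)$, where $V$ is a finite intersection of half-spaces (possibly $E$) and $f,\varphi\colon E\to[0,1]$ are Borel. We put
\[
Z_\tau(\gamma):=\int_0^se^{-r}f(\gamma(r))\,dr+e^{-s}\varphi(\gamma(s)),\qquad s:=\zeta\wedge\inf\{r\ge0:\gamma(r)\notin V\}.
\]
The \emph{memory} of $\eta\in\K$ with respect to $\tau$ is
\[
\Delta(\eta,\tau):=\int\big|\EE[Z_\tau(X^+)\mid X^-]-\EE[Z_\tau(X^+)\mid X]\big|^2\,d\hat\eta .
\]
\end{definition}

Note that $0\le Z_\tau\le1$. Also $\eta|V$ is finite by Lemma~\ref{lm_wall}, since the number of pieces of a path in an intersection is at most the sum of the numbers of its pieces in the intersected sets.

\begin{lemma}\label{lm_mem}
For a test $\tau=(V,f,\varphi)$ and a splice $\alpha*_U\beta$ put $\varphi_\beta(x):=\int Z_\tau\,dB_x$. Then $\varphi_\beta=\varphi$ off the wall and off $V$, and
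\[
\Delta(\alpha*_U\beta,\tau)\le\Delta\big(\alpha,(V\cap U,f,\varphi_\beta)\big)+\Delta\big(\beta,(V\cap U',f,\varphi)\big).
\]
\end{lemma}

\begin{proof}
The first claim is immediate. Call $\tau_1$ and $\tau_2$ the two tests on the right.

On $\{X\in U\}$ the past of a spliced path is the past of an $\alpha$-path within its current piece. Integrating out the prolongation turns $Z_\tau$ into $Z_{\tau_1}$ of the future of that $\alpha$-path.

On $\{X\in U'\}$ the value of $Z_\tau$ is $Z_{\tau_2}$ of the future of a $\beta$-path. The past consists of the past within the current $\beta$-piece, possibly preceded by an $\alpha$-piece. The latter is independent of the $\beta$-piece given the point of junction, so it may be dropped from the conditioning.

In both cases we condition on a $\sigma$-algebra lying between that of $X$ and that of the full past for $\alpha$, respectively $\beta$. Jensen's inequality gives the claim.
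\end{proof}

The main estimate says that memory can be made small at a small cost in cuts.

\begin{proposition}\label{prop_approx}
Let $\cS\subset\K$ be stable, $\eta\in\cS$, and $\eps>0$. For any tests $\tau_1,\dots,\tau_k$ there is an $\eta'\in\cS$ with $\|\kappa_{\eta'}\|\le\|\kappa_\eta\|+\eps$ and $\sum_i\Delta(\eta',\tau_i)<\eps$.
\end{proposition}

\begin{proof}
Fix $\delta>0$. By Lemma~\ref{lm_time} choose $\pi\in\Lip_b(E)$ with $\int(1-D\pi)^+d\mu\le\delta^2$. Let $b(c):=\|\sigma_c^-\|$. By~\eqref{eq_slice}, $\int b\,dc\le\delta^2$.

We only use regular levels $c$ whose wall is not charged by $\eta(0)+\eta(1)$; a.e.\ level is such. For these let
\[
\hat\eta_c:=\int\sum_t\delta_{(\gamma,t)}\,d\eta(\gamma),
\]
where the sum is over the times at which $\pi\circ\gamma$ crosses $c$ upwards. By Lemma~\ref{lm_wall}, $X_\#\hat\eta_c=\sigma_c^+$. The area formula for $\pi\circ\gamma$ and~\eqref{eq_tangent} give
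\begin{equation}\label{eq_coarea}
(D\pi)^+(X)\,\hat\eta=\int_\R\hat\eta_c\,dc .
\end{equation}

{\em Step 1.} Consider levels $c_0>c_1>\dots>c_{N+1}$ with $c_0>\sup\pi$ and $c_{N+1}<\inf\pi$; they will be chosen in Step~3. Put
\[
U_j:=\{\pi<c_j\},\qquad W_j:=\{c_{j+1}<\pi<c_j\},
\]
and define $\eta_0:=\eta$ and $\eta_j:=\eta*_{U_j}\eta_{j-1}$ for $1\le j\le N$. Then $\eta_N\in\cS$, and by~\eqref{eq_cost}
\begin{equation}\label{eq_B}
\|\kappa_{\eta_N}\|\le\|\kappa_\eta\|+B,\qquad B:=\sum_{j=1}^Nb(c_j).
\end{equation}
In each slab $W_j$ the transport $\eta_N$ has the same pieces as $\eta$. A piece ending on the upper wall of its slab is followed by a piece of the next slab, whose conditional law given all earlier pieces depends only on the point of junction. Any other piece ends the path.

Let $\tau=(V,f,\varphi)$ be one of the tests. Let $\varphi_0:=\varphi$, and for $j\ge1$ let $\varphi_j$ be the function of Lemma~\ref{lm_mem} for the splice defining $\eta_j$. On pairs $(\gamma,t)$ define
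\[
Y_j:=Z_{(V\cap U_j,f,\varphi_j)}(X^+),\qquad w_j(X):=\EE[Y_j\mid X]\quad\text{under }\hat\eta,
\]
with $w_j\colon E\to[0,1]$ Borel. These depend only on $c_0,\dots,c_j$. Define $Y_j'$ like $Y_j$, but with $X^+$ stopped at the first positive time at which it meets $\{\pi=c_{j+1}\}$.

Under $\hat\eta_N$, on $\{X\in W_j\}$, the conditional expectation of $Z_\tau(X^+)$ given the past and the whole current piece in $W_j$ is $Y_j'$. By Jensen's inequality and the minimizing property of conditional expectation,
\[
\Delta(\eta_N,\tau)\le\sum_{j=0}^N\int_{\{X\in W_j\}}|Y_j'-w_j(X)|^2\,d\hat\eta .
\]
On $\{X\in W_j\}$ the functions $Y_j$ and $Y_j'$ differ only along pieces that end on the lower wall. These pieces have total mass at most $b(c_{j+1})$. Along them $|Y_j-Y_j'|\le e^{-r}$, where $r$ is the time left to the end of the piece. Hence
\begin{equation}\label{eq_step1}
\Delta(\eta_N,\tau)\le\sum_{j=0}^N\int_{\{X\in W_j\}}|Y_j-w_j(X)|^2\,d\hat\eta+2B .
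\end{equation}

{\em Step 2.} Put $m_j(c):=\int|Y_j-w_j(X)|^2\,d\hat\eta_c$. Test~\eqref{eq_coarea} with $(Y_j-w_j(X))g(X)h(\pi(X))$, where $g$ runs over a universal family and $h$ is bounded Borel. This shows that for a.e.\ $c$ the function $w_j(X)$ is the conditional expectation of $Y_j$ given $X$ also under $\hat\eta_c$. Call $c<c_j$ \emph{$j$-admissible} if this holds for all $k$ tests.

Suppose that $c:=c_{j+1}$ is $j$-admissible, and put
\[
e_j:=\int_V\varphi_j^2\,d\sigma_{c_j}^+,\qquad n_j:=(\eta|V)(1)\big(\{c_{j+1}<\pi\le c_j\}\big).
\]
By the definition of $\varphi_{j+1}$, the conditional expectation of $Y_j'$ given $X$ under $\hat\eta_c$ is $\varphi_{j+1}(X)$. On $\{X\notin V\}$ we have $Y_j'=\varphi(X)=\varphi_{j+1}(X)$. Moreover $\hat\eta_c(\{Y_j\ne Y_j'\})\le b(c)$. Therefore
\begin{equation}\label{eq_var}
m_j(c)\le\int|Y_j-\varphi_{j+1}(X)|^2\,d\hat\eta_c\le\int_{\{X\in V\}}(Y_j')^2\,d\hat\eta_c-e_{j+1}+b(c).
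\end{equation}

For an upward crossing at a point of $V$, follow the path until it leaves $V\cap W_j$ or ends. Let $s$ be the time this takes and $y$ the point reached. By convexity,
\[
(Y_j')^2\le1-e^{-s}+\varphi_j(y)^2\le s+\varphi_j(y)^2 .
\]
Different crossings give non-overlapping time intervals, so $s$ has integral at most $\mu(W_j)$. There are three cases for $y$.
\begin{itemize}
\item The point $y$ is in $V$ and on the upper wall. It ends a piece in $U_j$, so these crossings contribute at most $e_j$ to the integral of $\varphi_j(y)^2$.
\item The point $y$ is on the lower wall. These crossings have mass at most $b(c)$.
\item Otherwise $y$ ends a piece in $V$, and $c<\pi(y)\le c_j$. These crossings have mass at most $n_j$.
\end{itemize}
With~\eqref{eq_var} this gives
\begin{equation}\label{eq_energy}
m_j(c_{j+1})\le e_j-e_{j+1}+\mu(W_j)+n_j+2b(c_{j+1}).
\end{equation}

Let $M_j$ be the sum of $m_j$ over the $k$ tests, and let $A$ be the sum of $\mu(E)+\|\eta|V\|$ over them. The constant $A$ does not depend on $\delta$, $\pi$ or the levels. Suppose that $c_{j+1}$ is $j$-admissible for all $j<N$. Since $e_0=0$ and $e_N\geq 0$, summing~\eqref{eq_energy} yields
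\begin{equation}\label{eq_sum}
\sum_{j=0}^{N-1}M_j(c_{j+1})\le A+2kB .
\end{equation}

{\em Step 3.} Let $\vartheta:=\delta/(1+2\|\pi\|_\infty)$. We choose the levels from the top down. Given $c_0,\dots,c_j$, call a $j$-admissible level $c$ \emph{bad} if
\[
M_j(c)\ge\vartheta+(2k+1/\delta)\,b(c).
\]
If there is no bad level, we stop and set $N:=j$. Otherwise let $s_j$ be the supremum of the bad levels, and take for $c_{j+1}$ a bad level with
\[
\int_{\{c_{j+1}<\pi<s_j\}}(D\pi)^+\,d\mu\le2^{-j-1}\delta .
\]
After $N$ such choices~\eqref{eq_sum} gives $N\vartheta+B/\delta\le A$. So the procedure stops, and $B\le A\delta$.

Almost every level in $(s_j,c_j)$ is $j$-admissible and not bad. The same holds for $j=N$ and a.e.\ level below $c_N$. We now use $1\le(D\pi)^++(1-D\pi)^+$ and~\eqref{eq_coarea} in~\eqref{eq_step1}. Only levels in $[\inf\pi,\sup\pi]$ contribute, and we obtain
\[
\sum_{i=1}^k\Delta(\eta_N,\tau_i)\le k\delta^2+k\delta+\delta+(2k+1/\delta)\delta^2+2kA\delta .
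\]
In view of~\eqref{eq_B}, $\eta':=\eta_N$ is as required when $\delta$ is small.
\end{proof}

The transport $\eta'$ need not be close to $\eta$, and small memory does not pass to limits. Minimality overcomes both difficulties.

\begin{proposition}\label{prop_select}
The set $\K$ contains a Markov transport.
\end{proposition}

\begin{proof}
{\em Step 1.} Consider the closed stable subsets of $\K$ that meet $\K_0$. By Lemma~\ref{lm_nonempty}, $\K$ is one of them. Since $\K_0$ is compact, so is the intersection of any chain of them. By Zorn's lemma there is a minimal one, say $\cS$. Put
\[
\cS':=\bigcap_{\tau_1,\dots,\tau_k,\ \eps>0}\overline{\Big\{\eta\in\cS:\sum_i\Delta(\eta,\tau_i)<\eps\Big\}},
\]
where the intersection is over all finite families of tests. We claim that $\cS'=\cS$.

Apply Proposition~\ref{prop_approx} to an element of $\cS\cap\K_0$, with $\eps$ tending to zero. By Lemma~\ref{lm_comp}, each of the closed sets in the intersection meets $\K_0$. These sets are directed downwards, so $\cS'$ meets $\K_0$.

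To see that $\cS'$ is stable, let $\alpha,\beta\in\cS'$ and let $O$ be an open neighborhood of $\alpha*_U\beta$. Fix tests $\tau_i=(V_i,f_i,\varphi_i)$ and $\eps>0$. By Lemma~\ref{lm_sep} there is a $\beta'\in\cS$ with
\[
\alpha*_U\beta'\in O,\qquad\sum_i\Delta\big(\beta',(V_i\cap U',f_i,\varphi_i)\big)<\eps/2 .
\]
This choice fixes the functions $(\varphi_i)_{\beta'}$. By Lemma~\ref{lm_sep} again there is an $\alpha'\in\cS$ with
\[
\alpha'*_U\beta'\in O,\qquad\sum_i\Delta\big(\alpha',(V_i\cap U,f_i,(\varphi_i)_{\beta'})\big)<\eps/2 .
\]
Then $\alpha'*_U\beta'\in\cS\cap O$, and $\sum_i\Delta(\alpha'*_U\beta',\tau_i)<\eps$ by Lemma~\ref{lm_mem}. Hence $\alpha*_U\beta\in\cS'$. By minimality $\cS'=\cS$.

{\em Step 2.} Let $f\colon E\to[0,1]$ be continuous, $F\in C_b(\Omega)$ and $\eps>0$. Let $O(f,F,\eps)$ be the set of $\eta\in\cS$ such that for some $w\in C_b(E)$
\[
\int|Z_f(X^+)-w(X)|^2\,d\hat\eta<\int|Z_f(X^+)-F(X^-)|^2\,d\hat\eta+\eps .
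\]
The integrands are bounded and continuous, so this set is open in $\cS$ by Lemma~\ref{lm_comp}. By Pythagoras' theorem it contains every $\eta\in\cS$ with $\Delta(\eta,(E,f,0))<\eps$. So it is dense by Step~1.

Let $F$ run over a universal family and $\eps$ over the positive rationals. Let $f$ run over a countable set which is $L^1(\mu)$-dense among the $[0,1]$-valued functions. Since $\cS$ is complete, Baire's theorem gives an $\eta$ in all the corresponding sets. For this $\eta$, functions of $X$ approximate $Z_f(X^+)$ in $L^2(\hat\eta)$ as well as functions of $X^-$ do. That is,
\[
\EE[Z_f(X^+)\mid X^-]=\EE[Z_f(X^+)\mid X].
\]
This extends to all bounded Borel $f$, because $\|Z_f(X^+)\|_{L^1(\hat\eta)}\le\|f\|_{L^1(\mu)}$. By Lemma~\ref{lm_crit}, $\eta$ is Markov.
\end{proof}

\section{Markov decomposition of currents}

We can now state the main result.

\begin{theorem}\label{th_main}
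Let $T$ be an acyclic normal one-dimensional current in a complete metric space $E$, with $\mu_T$ and $\mu_{\partial T}$ tight (as they always are if $E$ is separable). Then there is a transport $\eta$ such that
\begin{itemize}
\item[(i)] $\eta$-a.e.\ path is an arc parameterized by arclength;
\item[(ii)] $T=\int\ld\gamma\rd\,d\eta$ and $\mu_T=\int\mu_{\ld\gamma\rd}\,d\eta=X_\#\hat\eta$;
\item[(iii)] $\eta(0)=(\partial T)^-$ and $\eta(1)=(\partial T)^+$;
\item[(iv)] $\eta$ is Markov.
\end{itemize}
\end{theorem}

Claims (i)--(iii) make up theorem~5.1 from~\cite{PS1}. We prove at the same time the version for locally normal currents in the sense of~\cite{LW,ARV}. For these, $\mu_T$ and $\mu_{\partial T}$ are only required to be finite and tight on bounded sets.

\begin{theorem}\label{th_local}
Let $T$ be an acyclic locally normal one-dimensional current in a complete metric space. Then {\rm(i)--(iv)} hold for a $\sigma$-finite measure $\eta$ on curves which are defined on closed, possibly unbounded, intervals and spend finite time in each bounded set. In {\rm(iii)} only the endpoints that exist are counted, and in {\rm(iv)} the past and the future are $\gamma(t-\cdot)$ and $\gamma(t+\cdot)$.
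\end{theorem}

\begin{proof}[Proof of Theorems~\ref{th_main} and~\ref{th_local}]
Restricting to a closed separable set that carries $\mu_T$ and $\mu_{\partial T}$, we may assume that $E$ is separable. Again write $\nu^\pm:=(\partial T)^\pm$.

{\em Step 1.} If $T$ is normal, put $A_1:=E$ and use only the index $k=1$. Otherwise choose concentric spheres of radii tending to infinity which are $\mu_T$-null and bound balls on which $T$ is normal. Almost every radius will do, by slicing (see section~2.1 from~\cite{ARV}). Let $A_1$ be the first open ball and $A_2,A_3,\dots$ the successive open annuli.

Each $T\res A_k$ is normal and acyclic. Let $\rho_k$ be the Markov transport given for it by Proposition~\ref{prop_select}, with the trivial paths discarded. Its paths spend almost all their time in $A_k$, and we say that they have \emph{label} $k$.

The measure $\rho:=\sum_k\rho_k$ has occupation measure $\mu_T$ and satisfies~\eqref{eq_tangent}. It is Markov because the $A_k$ are disjoint. Its endpoint measures are finite on bounded sets, and $\rho(0)=\nu^-+\kappa$, $\rho(1)=\nu^++\kappa$ for some $\kappa\ge0$. It remains to remove the cuts $\kappa$.

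{\em Step 2.} To a path ending at $y$ we attach a successor with probability $\frac{d\kappa}{d\rho(1)}(y)$. The successor is drawn from $\rho$ conditioned to start at $y$. To a path starting at $y$ we attach a predecessor with probability $\frac{d\kappa}{d\rho(0)}(y)$, drawn from $\rho$ conditioned to end at $y$.

Start with $\gamma_0$ distributed according to $\rho$, and iterate these rules independently in the two directions. This gives a $\sigma$-finite measure $Q$ on sequences $(\gamma_n)_{n\in J}$, where $J\subset\Z$ is an interval containing $0$. Both rules give a pair of consecutive paths the same law, namely
\[
\int\rho(\,\cdot\mid\gamma(\zeta)=y)\otimes\rho(\,\cdot\mid\gamma(0)=y)\,d\kappa(y).
\]
Hence the shift of indices maps $Q\res\{1\in J\}$ to $Q\res\{-1\in J\}$.

We claim that $Q$-a.e.\ each label occurs only finitely often. The set where $\gamma_0$ has label $k$ has finite measure. Consider its subsets where $\gamma_0$ is the first, the second, and so on, of infinitely many terms with label $k$. They are disjoint and of equal measure, hence null. The same holds when counting from the last term.

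Let $N$ be the set where some label occurs infinitely often. By the above, $J=\Z$ a.e.\ on $N$, so $Q\res N$ is shift invariant. The law $\rho'\le\rho$ of $\gamma_0$ under $Q\res N$ thus has $\rho'(0)=\rho'(1)$. Write its occupation measure as $g\mu_T$, $0\le g\le1$. By~\eqref{eq_tangent} the current $\int\ld\gamma\rd\,d\rho'$ equals $T\res g$, and it is a cycle of $T$. Hence $g=0$. Since there are no trivial paths, $Q(N)=0$.

{\em Step 3.} Call the first term with the least label the \emph{base} of a sequence. Let $\eta$ be the image under concatenation of $Q\res\{\gamma_0\text{ is the base}\}$. If $T$ is normal, the sequences are finite and $\eta$ is a transport. In general, a sequence that is infinite in one direction leaves every bounded set in that direction. So the curves are as in Theorem~\ref{th_local}.

By shift invariance, the joint law of past and future under $\hat\eta$ can be obtained by drawing a sequence from $Q$ and marking a time in $\gamma_0$ according to Lebesgue measure. Thus $\eta$ has occupation measure $\mu_T$, satisfies~\eqref{eq_tangent}, and its curves have unit speed. This gives~(ii). The initial points are distributed as $\gamma_0(0)$ under $Q\res\{-1\notin J\}$, that is, according to $\nu^-$. The terminal points are treated in the same way, which gives~(iii).

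The two parts of $\gamma_0$ are independent given the marked point, since $\rho$ is Markov. Given $\gamma_0$, the predecessors and the successors are independent, and their laws depend only on its initial and on its terminal point respectively. This gives~(iv).

It remains to prove injectivity. Fix $k$ and let $W:=A_1\cup\dots\cup A_k$. By Lemma~\ref{lm_time} for $T\res W$, choose $\pi_n$ with $\sum_n\int_W(1-D\pi_n)^+d\mu_T<\infty$. For $\eta$-a.e.\ $\gamma$, if $s\le t$, $\gamma(s)=\gamma(t)$ and $\gamma(r)\in W$ for a.e.\ $r\in[s,t]$, then
\[
t-s=\int_s^t(1-D\pi_n)(\gamma(r))\,dr\le\int_{\gamma^{-1}(W)}(1-D\pi_n)^+(\gamma(r))\,dr\longrightarrow0 .
\]
Since $k$ is arbitrary, (i) follows.
\end{proof}

\begin{remark}\label{rem_open}
Definition~\ref{def_markov} concerns $\mu_T$-typical points. It says nothing, for instance, about an isolated crossing of two arcs. We do not know whether $\eta$ can always be chosen Markov at all predictable stopping times. Nor do we know whether every cycle is represented by a time-homogeneous Markov process on infinite curves, because for cycles Lemma~\ref{lm_time} fails and the cost of the cuts is not controlled. For cycles in $\R^n$, Corollary~\ref{co_app}(ii) gives a Markov process which may be inhomogeneous in time.
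\end{remark}

\section{Necessity of the set-theoretic assumption}

A cardinal $\lambda$ is an \emph{Ulam number} if no probability measure defined on all subsets of $\lambda$ vanishes on all points. The example below rests on a standard fact of set theory: the iterated powers of such a measure have no projective limit when they are ordered so as to live on decreasing sequences of ordinals.

\begin{theorem}\label{th_ulam}
If $\lambda$ is an Ulam number, then the conclusion of Theorem~\ref{th_main} holds for every acyclic normal current in every complete metric space of density character at most $\lambda$. If it is not, then some such space carries an acyclic normal current $T$ with $\partial T=\delta_\omega-\delta_o$, where the points $o$ and $\omega$ are joined by no continuous curve. In particular, this $T$ has no decomposition in curves satisfying {\rm(iii)}.
\end{theorem}

\begin{proof}
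In the first case all finite Borel measures on the space are tight (proposition~7.2.10 from~\cite{Bog}).

In the second case let $\mathfrak k\le\lambda$ be the least cardinal that is not an Ulam number, and let $m$ be a probability measure on its subsets which vanishes on points. By minimality all proper initial segments of $\mathfrak k$ are $m$-null. On all subsets of $\mathfrak k^n$ define
\[
m_n(A):=\int\cdots\int1_A(\alpha_1,\dots,\alpha_n)\,dm(\alpha_1)\cdots dm(\alpha_n),
\]
where the integral in $\alpha_1$ is the innermost. This is a probability measure concentrated on $\{\alpha_1>\dots>\alpha_n\}$. Forgetting $\alpha_n$ maps it to $m_{n-1}$.

Let $\Gamma$ be the metric tree whose vertices are the finite strictly decreasing sequences in $\mathfrak k$. Its root $o$ is the empty sequence. A vertex $s=(\alpha_1,\dots,\alpha_n)$ is joined to $(\alpha_1,\dots,\alpha_{n-1})$ by an edge $I_s$ of length $2^{-n}$, oriented away from the root. Let $h<1$ be the distance to $o$. Put $E:=\Gamma\cup\{\omega\}$, $h(\omega):=1$, and for $x,y\in\Gamma$
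\[
d(x,y):=\min\{d_\Gamma(x,y),\,2-h(x)-h(y)\},\qquad d(x,\omega):=1-h(x).
\]
This is a distance for which $h$ is $1$-Lipschitz, and $E$ has density character $\mathfrak k$. The space is complete. Indeed, along a Cauchy sequence either $h\to1$, and the limit is $\omega$, or the sequence eventually stays in a subtree of finite depth. Such a subtree is complete, and on it $d=d_\Gamma$ at small distances.

Define
\[
T:=\sum_{n\ge1}\int\ld I_s\rd\,dm_n(s).
\]
By dominated convergence this is a current of mass at most $1$, and $T(1\,dh)=1$. The boundary telescopes:
\[
\partial T(f)=\lim_n\int f\,dm_n-f(o)=f(\omega)-f(o).
\]
If $C$ is a cycle of $T$, then $\MM(T-C)\ge(T-C)(1\,dh)=1=\MM(T)$, so $C=0$. Thus $T$ is normal and acyclic.

Suppose that a continuous curve joins $o$ to $\omega$, and stop it when it first reaches $\omega$. Before that time it runs in $\Gamma$, with $h\to1$. For each $n$ it eventually satisfies $h>1-2^{-n}$, and from then on it stays above a single vertex $s_n$ of generation $n$. Each $s_{n+1}$ extends $s_n$. This gives an infinite strictly decreasing sequence of ordinals, which is impossible.
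\end{proof}

\appendix

\section{An application to curves of measures}\label{sec_app}

Let $(\mu_t)_{t\in[0,1]}$ be probability measures on a Polish space $E$. The laws of processes $(X_t)_{t\in[0,1]}$ with these marginals form a compact Hausdorff space $\mathcal M$ under narrow convergence of finite-dimensional distributions. For $\alpha,\beta\in\mathcal M$, let $\alpha*_r\beta$ be the law that agrees with $\alpha$ on $[0,r]$ and with $\beta$ on $[r,1]$, the two parts being independent given $X_r$.

Let $\F_s:=\sigma(X_r:r\le s)$. Here a law is called Markov if $\EE[\varphi(X_t)\mid\F_s]=\EE[\varphi(X_t)\mid X_s]$ for \emph{all} $s\le t$ and all bounded Borel $\varphi$.

\begin{theorem}\label{th_app}
Let $\cP\subset\mathcal M$ be nonempty, closed, and stable under all the operations $*_r$. Suppose that for every $t$
\begin{equation}\label{eq_cont}
\lim_{s\to t}\ \sup_{\eta\in\cP}\int1\wedge d(X_s,X_t)\,d\eta=0 .
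\end{equation}
Then $\cP$ contains a Markov law.
\end{theorem}

\begin{proof}
A test is now a finite family $\tau$ of pairs $(t_i,\varphi_i)$ with $\varphi_i$ bounded Borel. With norms in $L^2(\eta)$, put
\begin{gather*}
\bar H(\eta,s):=\sum_i\big\|\EE[\varphi_i(X_{t_i})\mid\F_s]\big\|^2,\qquad H(\eta,s):=\sum_i\big\|\EE[\varphi_i(X_{t_i})\mid X_{s\wedge t_i}]\big\|^2,\\
\Delta(\eta,\tau):=\sup_s\big(\bar H(\eta,s)-H(\eta,s)\big).
\end{gather*}

{\em Step 1.} We show that every nonempty stable $\cS\subset\cP$ contains an $\eta$ with $\Delta(\eta,\tau)\le\eps$. The function $\bar H$ is nondecreasing in $s$. The function $H$ is lower semicontinuous in $s$ by~\eqref{eq_cont}, since
\[
\|\EE[Y\mid X_s]\|^2=\sup_{w\in\Lip_b(E)}\EE\big[2Yw(X_s)-w(X_s)^2\big].
\]
Take any $\eta_0\in\cS$. If $\bar H(\eta_0,s)-H(\eta_0,s)\ge\eps$ for some $s$, there is thus a largest such time $s_1$. Put $\eta_1:=\eta_0*_{s_1}\eta_0$. On $[s_1,1]$ this does not change $H$ and does not increase $\bar H$, and $\bar H(\eta_1,s_1)=H(\eta_1,s_1)$.

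Repeating the operation gives a time $s_2<s_1$ and a law $\eta_2$ with
\[
H(\eta_2,s_2)=H(\eta_1,s_2)\le\bar H(\eta_1,s_2)-\eps\le H(\eta_1,s_1)-\eps .
\]
Since $H\ge0$, the procedure stops after finitely many steps.

{\em Step 2.} The operation $*_r$ is separately continuous. Indeed, let $F$ and $G$ be bounded continuous functions of finitely many coordinates in $[0,r]$ and in $[r,1]$ respectively. Then $\int FG\,d(\alpha*_r\beta)=\int F\,u(X_r)\,d\alpha$, where $u(X_r)=\EE_\beta[G\mid X_r]$, and $u$ can be approximated in $L^1(\mu_r)$ by bounded continuous functions. The other variable is symmetric.

Let $\cS$ be a minimal nonempty closed stable subset of $\cP$. Let $\cS'$ be the intersection of the closures of all the sets $\{\eta\in\cS:\Delta(\eta,\tau)<\eps\}$. By Step~1 and compactness it is nonempty. One has
\[
\Delta(\alpha*_r\beta,\tau)\le\Delta(\alpha,\tau_\beta)+\Delta(\beta,\tau),
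\]
where $\tau_\beta$ is obtained from $\tau$ by replacing each pair with $t_i>r$ by $(r,\EE_\beta[\varphi_i(X_{t_i})\mid X_r=\cdot\,])$. Given $\alpha,\beta\in\cS'$, approximate first $\beta$ by $\beta'\in\cS$ with $\Delta(\beta',\tau)$ small. Then approximate $\alpha$ by $\alpha'\in\cS$ with $\Delta(\alpha',\tau_{\beta'})$ small. This shows that $\alpha*_r\beta\in\cS'$. Hence $\cS'=\cS$.

{\em Step 3.} Fix rational times $a_1\le\dots\le a_n\le t$ and a rational $\eps>0$. Fix also $\varphi$ and $F$ in universal families on $E$ and on $E^{n+1}$. Consider the set of $\eta\in\cS$ such that for every $s\in[a_n,t]$ there is a $w\in\Lip_b(E)$ with
\[
\|\varphi(X_t)-w(X_s)\|^2<\|\varphi(X_t)-F(X_{a_1},\dots,X_{a_n},X_s)\|^2+\eps .
\]
By~\eqref{eq_cont} both sides are jointly continuous in $(\eta,s)$. Since $[a_n,t]$ is compact, the set is open. It is dense by Step~2.

By Baire's theorem some $\eta$ lies in all these sets. By~\eqref{eq_cont}, $\F_s$ is generated up to null sets by $X_s$ and the $X_a$ with rational $a\le s$. So $\eta$ has the Markov property for all $s\le t$ with $t$ rational. Using~\eqref{eq_cont} once more, it has it for all $t$.
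\end{proof}

\begin{corollary}\label{co_app}
In each of the following cases there is a Markov process with marginals $\mu_t$ and with the stated property.
\begin{itemize}
\item[(i)] Let $1<p<\infty$, and let $(\mu_t)$ be an absolutely continuous curve in the $p$-Wasserstein space over $E$ with metric speed $|\dot\mu|\in L^p(0,1)$. The paths are absolutely continuous, and $\EE\int_0^1|\dot X_t|^p\,dt=\int_0^1|\dot\mu_t|^p\,dt$.
\item[(ii)] Let $(\mu_t)$ be a narrowly continuous solution of $\partial_t\mu_t+\mathrm{div}(v_t\mu_t)=0$ in $\R^n$ with $\int_0^1\!\int|v_t|\,d\mu_t\,dt<\infty$. The paths are integral curves of $v$.
\item[(iii)] Let $(\mu_t)$ be a narrowly continuous family on $\R^n$, with finite first moments, that increases in convex order. The process is a martingale.
\end{itemize}
\end{corollary}

\begin{proof}
(i) Let $\cP$ be defined by $\|d(X_s,X_t)\|_{L^p}\le\int_s^t|\dot\mu|$ for all $s<t$. It is closed, satisfies~\eqref{eq_cont}, and is stable by Minkowski's inequality. It is nonempty by Lisini's theorem~\cite{Lis}, which gives a law on absolutely continuous curves with marginals $\mu_t$ and $\EE|\dot X_t|^p=|\dot\mu_t|^p$ for a.e.\ $t$.

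For a law in $\cP$ the sums $\sum_i d(X_{t_i},X_{t_{i+1}})^p/(t_{i+1}-t_i)^{p-1}$ over dyadic partitions increase under refinement, and have expectation at most $\int|\dot\mu|^p$. So the process has an absolutely continuous modification with $\EE\int|\dot X|^p\le\int|\dot\mu|^p$. The opposite inequality holds for every such process with these marginals.

(ii) Let $\cP$ consist of the laws on integral curves with marginals $\mu_t$. It is nonempty by the superposition principle (theorem~3.4 from~\cite{AC}). It is stable, and $\EE|X_t-X_s|\le\int_s^t\!\int|v_r|\,d\mu_r\,dr$ gives~\eqref{eq_cont}. It is tight in $C([0,1];\R^n)$ by the de la Vall\'ee-Poussin criterion. It is closed there, as one sees by approximating $v$ with continuous fields as in Lemma~\ref{lm_comp}. Hence it is compact in $\mathcal M$.

(iii) Let $\cP$ consist of the martingale laws in $\mathcal M$. It is nonempty by~\cite{HR}, and it is stable. It is closed because the $\mu_t$ are uniformly integrable. With $\psi(x):=\sqrt{1+|x|^2}$ and $s<t$,
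\[
\EE\big[\psi(X_t)-\psi(X_s)-\nabla\psi(X_s)\cdot(X_t-X_s)\big]=\int\psi\,d(\mu_t-\mu_s).
\]
The right-hand side tends to zero with $t-s$. The integrand on the left is nonnegative, and it is bounded away from zero on $\{|X_s|\le R,\ |X_t-X_s|\ge\eps\}$. This gives~\eqref{eq_cont}.
\end{proof}

\begin{remark}
For $E=\R$ and $p=2$, claim~(i) is the existence theorem of~\cite{BJ2}. For $n=1$, claim~(iii) is contained in Kellerer's theorem~\cite{Kel}. The filtration matters in~(iii): we use $\F_s$ itself. For the filtration enlarged to satisfy the usual conditions, Pammer, Robinson and Schachermayer~\cite{PRS} give a counterexample in $\R^4$ and prove existence after a Gaussian regularization.
\end{remark}

\end{document}
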